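\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,amscd}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\begin{document}

\title[Rigidity of 5-manifolds]{Rigidity of 5-manifolds with arbitrary fundamental group and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact 5-manifold with any fundamental group $\pi$. We show that a manifold simple homotopy equivalent to $M$ is homeomorphic to $M$ once two invariants vanish. Both lie in groups which depend only on $\pi$ and the orientation character. This extends the classification of fake lens spaces to all closed 5-manifolds with fundamental group of odd order. It also shows that homotopic diffeomorphisms of a 4-manifold are topologically pseudo-isotopic when its fundamental group is a torsion-free Farrell--Jones group of dimension at most five. Finally, we study to what extent the homotopy type of a 5-manifold is determined by its symmetric chain complex.
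\end{abstract}

\maketitle

\section{Introduction}

By the work of Smale \cite{Smale} and Barden \cite{Barden}, two closed, smooth, simply connected 5-manifolds are diffeomorphic as soon as they are homotopy equivalent. This fails in the presence of a fundamental group. One simple homotopy type may contain infinitely many fake lens spaces, which are told apart by the Atiyah--Singer $\rho$-invariant \cite[\S14E]{Wall}. Moreover, $S^1\times\CP^2$ is homotopy equivalent to a manifold with non-zero Kirby--Siebenmann class.

Away from the aspherical case, classification theorems for non-simply connected 5-manifolds have restricted both $\pi_1$ and $\pi_2$. Hambleton and Su \cite{HS} treat certain manifolds with $\pi_1=\Z/2$, and Ottenburger \cite{Ott} a family with finite cyclic $\pi_1$. Kreck and L\"uck \cite{KL} treat surface groups when $\pi_2=0$, and Kreck and Su \cite{KSu} treat free groups when $\pi_2$ is torsion-free. Amelotte, Cutler and So \cite{ACS} draw attention to how little is known in general, even about homotopy types. They, and independently Li and Zhu \cite{LZ}, determine the homotopy type after one suspension, under hypotheses on $H_1$.

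In this paper we compare homotopy types and homeomorphism types of 5-manifolds with no restriction on either group. We find that the two examples above illustrate the only ways in which rigidity can fail.

We need some notation. Let $M$ be a compact, connected, topological 5-manifold, not necessarily orientable, and let $c\colon M\to B\pi$ classify its universal cover $\wt M$. A \emph{structure} on $M$ is a simple homotopy equivalence $f\colon M'\to M$ of compact manifolds which is a homeomorphism on boundaries. It has a class $s(f)$ in Ranicki's structure group $\cS_6(M)$, and we put
\[
s_\pi(f)=c_*s(f)\in\cS_6(B\pi).
\]
The group $\cS_6(B\pi)$ measures the failure of the surgery assembly map of $\pi$ to be an isomorphism, and $s_\pi(f)$ is a higher $\rho$-invariant in the sense of \cite{Wein,WXY}. Secondly, let
\[
\kappa(f)\in H_1(\pi;\Z/2)
\]
be the image of the Poincar\'e dual of the Kirby--Siebenmann class of the closed manifold $M'\cup_\partial M$. When $M$ is closed, $\kappa(f)=0$ means that $f^*\ks(M)=\ks(M')$. Both invariants vanish if $f$ is a homeomorphism. Our main theorem is a converse.

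\begin{thm}\label{main}
Let $M$ be a compact, connected 5-manifold with arbitrary fundamental group $\pi$, and let $f\colon M'\to M$ be a structure with
\[
s_\pi(f)=0\qquad\text{and}\qquad\kappa(f)=0.
\]
Then there is a homeomorphism $M'\to M$ which agrees with $f$ on the boundary and induces the same maps as $f$ on $\pi_1$ and on the homology of universal covers. If $\wt M$ is spin, then the second condition follows from the first.
\end{thm}

The map $f$ itself is usually not homotopic to a homeomorphism. The kernel of $s_\pi$ is a quotient of $H_4(B\pi,M;\Z/2)$, and the theorem says that every element of it with $\kappa=0$ is realised by a self-equivalence of $M$. For elements carried by a 3-sphere such self-equivalences come from Novikov's pinch construction (compare \cite{CH}). Most elements are not of this kind, and they include the action of the surgery obstructions coming from $H_4(\pi;\Z/2)$. The smooth fake $\CP^3$'s show that there is no such theorem in dimension six.

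The invariants can be made explicit in two important cases. We say that $\pi$ \emph{satisfies} (FJ) if it is torsion-free, satisfies the Farrell--Jones conjecture, and has cohomological dimension at most $5$. The conjecture is known for hyperbolic, CAT(0), solvable and 3-manifold groups, among many others \cite{Lueck}.

\begin{thm}\label{closed}
Let $M$ be a closed 5-manifold with fundamental group $\pi$.
\begin{enumerate}[label=\normalfont(\arabic*)]
\item Let $\pi$ be finite and $M$ oriented. The manifolds $M'$ admitting a structure $M'\to M$ with $\rho(M')=\rho(M)$ fall into a finite number of homeomorphism types, bounded in terms of $\pi$ alone. If $\pi$ has odd order, they are all homeomorphic to $M$.
\item Let $\pi$ satisfy \textup{(FJ)}. If $f\colon M'\to M$ is a homotopy equivalence with $f^*\ks(M)=\ks(M')$, then $M'$ is homeomorphic to $M$. The condition on $\ks$ is automatic if $\wt M$ is spin.
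\item The smooth manifolds homeomorphic to $M$ fall into at most $|H_2(\pi;\Z/2)|$ diffeomorphism types.
\end{enumerate}
\end{thm}

Thus a closed, smooth 5-manifold with fundamental group of odd order is determined up to diffeomorphism by its simple homotopy type and $\rho$-invariant, exactly as for fake lens spaces. Part (2) fails for $\pi=\Z^6$, as we show in Example~\ref{sharp}.

We give two applications. The first uses the case of non-empty boundary. For closed, simply connected 4-manifolds, homotopy implies pseudo-isotopy \cite{Kreck79,Quinn}. Krannich and Kupers \cite{KK} extended this to diffeomorphisms of closed orientable 4-manifolds with free fundamental group, and showed that it is false in general.

\begin{thm}\label{pseudo}
Let $X$ be a compact, connected 4-manifold with fundamental group $\pi$, and let $g$ be a homeomorphism of $X$ which is homotopic to the identity relative to $\partial X$.
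\begin{enumerate}[label=\normalfont(\arabic*)]
\item Let $\pi$ satisfy \textup{(FJ)}. If $g$ is a diffeomorphism, or if $\wt X$ is spin, then $g$ is topologically pseudo-isotopic to the identity.
\item Let $X$ be closed and oriented, with $\pi$ of odd order. Then $g$ is topologically pseudo-isotopic to the identity if and only if, for some homotopy $g\simeq\mathrm{id}$, the mapping torus of $g$ with its induced map to $B\pi$ has zero $\rho$-invariant.
\end{enumerate}
If $g$ is a diffeomorphism and $H_2(\pi;\Z/2)=0$, the pseudo-isotopy may be taken to be smooth.
\end{thm}

For oriented $X$, the passage from topological to smooth pseudo-isotopies in the last sentence is due to Orson, Powell and Randal-Williams \cite{OPRW}. They also show that it is not possible for all $\pi$.

The second application concerns the homotopy type itself. A closed oriented 5-manifold has a symmetric Poincar\'e complex $(C(\wt M),\varphi)$ over $\Z\pi$ \cite{ATS}. This is the chain complex of $\wt M$, together with the duality map and the higher homotopies expressing its symmetry.

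\begin{thm}\label{homotopy}
Suppose that neither $\pi$ nor $H_1(\pi;\Z)$ has an element of order two. Closed oriented 5-manifolds with fundamental group $\pi$, homotopy equivalent symmetric Poincar\'e complexes, and the same Kirby--Siebenmann class in $H_1(\pi;\Z/2)$ fall into at most
\[
|H_3(\pi;\Z/2)|\cdot|H_7(\pi;\Z/2)|
\]
oriented homotopy types.
\end{thm}

The bound equals $1$ when $\pi$ has odd order or cohomological dimension at most $2$. For the fundamental group of an orientable surface or a knot complement, Theorems~\ref{closed} and~\ref{homotopy} therefore give complete algebraic invariants of the homeomorphism type. We do not determine which symmetric complexes occur.

Section~\ref{prelim} collects facts from surgery theory and computes some bordism groups. Section~\ref{strategy} outlines the proof of Theorem~\ref{main}, which is carried out in Section~\ref{hypersurface}. In Section~\ref{analysis} we analyse the invariants and prove Theorem~\ref{closed}. The two applications occupy Section~\ref{applications}.

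\section{Preliminaries}\label{prelim}

Manifolds are topological unless stated otherwise. Every space that we consider carries an orientation character, pulled back from the manifold under study. Homology with coefficients in $\Z$ or $\LL$, and the involution on group rings, are twisted by it. We write $\sigma$ for the signature, $E_8$ for Freedman's closed spin 4-manifold of signature $8$, and $*\CP^2$ for the homotopy $\CP^2$ with $\ks=1$.

\subsection{Structure groups}

Let $\LL$ be the 1-connective quadratic $L$-spectrum of $\Z$. Its non-zero homotopy groups in degrees at most $6$ are $\Z/2,\Z,\Z/2$, in degrees $2,4,6$. For each connected space $Y$ there is a natural exact sequence
\begin{equation}\label{ses}
H_6(Y;\LL)\to L^s_6(\Z\pi_1Y)\to\cS_6(Y)\to H_5(Y;\LL)\to L^s_5(\Z\pi_1Y).
\end{equation}
We use the following facts from \cite[\S\S15--18, Appendices A and C]{Ranicki}.
\begin{enumerate}[label=(S\arabic*)]
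\item\label{S1} If $Y\to Z$ is an isomorphism on $\pi_1$, there is a natural exact sequence
\[
H_6(Z,Y;\LL)\xrightarrow{\iota}\cS_6(Y)\to\cS_6(Z)\to H_5(Z,Y;\LL).
\]
The composite of $\iota$ with $\cS_6(Y)\to H_5(Y;\LL)$ is the boundary map.
\item\label{S2} For a compact 5-manifold $X$, the map $s$ is a bijection from equivalence classes of structures on $X$ to $\cS_6(X)$. It commutes with extending a structure from a codimension zero submanifold by the identity. For closed $X$, the image of $s(f)$ under
\[
\cS_6(X)\to H_5(X;\LL)\to H_3(X;\Z/2)
\]
is $k\cap[X]$, where $k\in H^2(X;\Z/2)$ is the Kervaire class of the normal invariant of $f$.
\item\label{S3} Let $E$ be a compact, connected 6-manifold. A structure on $\partial E$ extends to a simple homotopy equivalence of manifold pairs $(E',\partial E')\to(E,\partial E)$ if and only if its class maps to zero in $\cS_6(E)$.
\end{enumerate}
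If $(Z,Y)$ is 2-connected, the Atiyah--Hirzebruch spectral sequence gives a natural isomorphism
\begin{equation}\label{H4}
H_6(Z,Y;\LL)\cong H_4(Z,Y;\Z/2).
\end{equation}
We also need that a degree one normal map $V'\to V$ of closed oriented 4-manifolds, with Kervaire class $k$, satisfies
\begin{equation}\label{ksformula}
\ks(V')-\ks(V)\equiv\langle k^2,[V]\rangle+\tfrac18\big(\sigma(V')-\sigma(V)\big)\pmod 2;
\end{equation}
see \cite[Annex C]{KS} or \cite{KT}. Finally, let $F$ be a finitely generated free group. Then finitely generated projective $\Z F$-modules are free, $\Wh(F)=0$, and $L_6(\Z F)=L_6(\Z)=\Z/2$ for every orientation character \cite{Bass,Stallings,Cappell}.

\subsection{Some bordism groups}

Let $Y$ be a space with classes $w=(w_1,w_2)$ in mod $2$ cohomology. Let $\Omega_n(Y,w)$ be the bordism group of closed $n$-manifolds $X$ with a map to $Y$ and an identification of the pullback of $w$ with $(w_1(X),w_2(X))$. This is normal bordism over a space which fibres over $Y$ with 3-connected fibre $B\mathrm{TopSpin}$.

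When $w_1=0$ we write $w$ for $w_2$. There is then a spectral sequence \cite{Teichner}
\begin{equation}\label{james}
E^2_{p,q}=H_p(Y;\Omega_q^{\mathrm{TopSpin}})\Longrightarrow\Omega_{p+q}(Y,w).
\end{equation}
The coefficients for $0\le q\le5$ are $\Z,\Z/2,\Z/2,0,\Z\langle E_8\rangle,0$. The term $E_{0,4}$ survives, as it is detected by $\sigma$. If $w$ is the reduction of an integral class, then \eqref{james} is the Atiyah--Hirzebruch spectral sequence of a Thom space. In that case the differentials $d_2$ leaving the rows $q=0,1$ are given by reduction mod $2$ followed by the dual of $Sq^2+w$.

The next two lemmas are essentially computations of Kreck and Su \cite[\S3]{KSu}.

\begin{lemma}\label{KA2}
Let $A$ be a torsion-free abelian group, $K=K(A,2)$, and $w\in H^2(K;\Z/2)$. Then $\Omega_5(K,w)=0$. The map $(\sigma/8,\ks)$ embeds the kernel of $\Omega_4(K,w)\to H_4(K)$ in $\Z\oplus\Z/2$. If $w=0$, this kernel is generated by $E_8$.
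\end{lemma}

\begin{proof}
By passing to a colimit we may assume that $A$ is finitely generated. Then $H^*(K;\Z/2)=\mathbb F_2[x_1,\dots,x_n]$, with $w=0$ or $w=x_1$. The complex $(H^*(K;\Z/2),Sq^2+w)$ is a tensor product of copies of $(\mathbb F_2[x],Sq^2)$, which has homology only in degree $0$, and at most one copy of the acyclic complex $(\mathbb F_2[x],Sq^2+x)$. So it is exact in positive degrees.

The only term of total degree $5$ in \eqref{james} is $E_{4,1}$, and it therefore vanishes at $E^3$. The group $E^3_{2,2}$ is dual to the kernel $\{0,w\}$ of $Sq^2+w$ on $H^2$. Hence $E_8$ generates the kernel in the statement if $w=0$, and a subgroup of index at most two otherwise. In the latter case map $*\CP^2\sqcup-\CP^2$ to $K$ using an element $a\in A$ with $w(a)=1$. This class lies in the kernel and has $\sigma=0$ and $\ks=1$. It is thus not a multiple of $E_8$, and it has order two.
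\end{proof}

\subsection{A test for null-bordism}

Suppose that $\pi_1Y=F$ is free on $t_1,\dots,t_n$, and let $X$ represent an element of $\Omega_5(Y,w)$. Make $X\to BF=\bigvee S^1$ transverse to a point of each circle. We call the preimages $V_1,\dots,V_n$ the \emph{slices} of $X$. They are closed oriented 4-manifolds with trivial normal bundle, and they lift to $\wt Y$. The class $\ks(X)\cap[X]$ maps to $\sum\ks(V_i)[t_i]\in H_1(F;\Z/2)$.

The numbers $\sigma(V_i)$ are homotopy invariants of $X\to BF$. This is Novikov's theorem on codimension one signatures \cite{Novikov}, applied to the orientation cover if necessary.

\begin{lemma}\label{test}
Let $Y$ be a connected space with $\pi_1Y$ finitely generated free, $\pi_2Y$ torsion-free, and $\pi_iY=0$ for $i\ge3$. Suppose that $X$ represents a class in $\Omega_5(Y,w)$ and has zero fundamental class in $H_5(Y)$. Then:
\begin{enumerate}[label=\normalfont(\roman*)]
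\item each $\sigma(V_i)$ is divisible by $8$, and $\ks(V_i)\equiv\sigma(V_i)/8$ if $w_2$ vanishes on $\pi_2Y$;
\item $X$ is null-bordant if and only if $\sigma(V_i)=0$ and $\ks(V_i)=0$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Mayer--Vietoris sequence of $Y$ over the graph $BF$ contains
\[
\Omega_5(\wt Y,w)\to\Omega_5(Y,w)\to\textstyle\bigoplus_{i=1}^n\Omega_4(\wt Y,w),
\]
where the second map takes slices. It maps to the corresponding sequence in homology, so each $V_i$ has zero fundamental class in $H_4(\wt Y)$. Now apply Lemma~\ref{KA2}.
\end{proof}

\section{Strategy for proving the main theorem}\label{strategy}

Let $f$ be a structure on $M$ with $s_\pi(f)=0$. By \ref{S1} and \eqref{H4},
\begin{equation}\label{z}
s(f)=\iota(z)\qquad\text{for some }z\in H_4(B\pi,M;\Z/2).
\end{equation}
We will construct an $s$-cobordism from $M$ to $M'$ as follows.
\begin{itemize}
\item The class $z$ comes from a 3-complex $L$ with \emph{free} fundamental group, whatever $\pi$ may be.
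\item In general $L$ does not embed in $M$, but a thickening $N$ of it embeds in $M\times I$. Let $Q=\partial N$, and let $E$ be the exterior of $N$.
\item There is a manifold $E'\simeq E$ which is a cobordism from $M$ to $M'$ with one more boundary component $Q'\simeq Q$.
\item Since $\pi_1Q'$ is free, we can fill in $Q'$ by a manifold $N'$ with the same chain complex as $N$. Then $E'\cup N'$ is an $s$-cobordism.
\end{itemize}
The homotopy equivalence $Q'\to Q$ is not required to extend to a map $N'\to N$. This is why the resulting homeomorphism need not be homotopic to $f$.

We begin with the complex $L$. Let $Y$ be a connected CW complex with fundamental group $\pi$, and let $F\to\pi$ be a surjection from a non-trivial, finitely generated free group. Replace $Y\to B\pi$ by a fibration, and let $Y_F$ be its pullback to $BF$. Note that $H_4(BF,Y_F;\Z/2)=H_3(Y_F;\Z/2)$.

\begin{lemma}\label{complexL}
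Let $z\in H_4(B\pi,Y;\Z/2)$ and $w\in H^2(Y;\Z/2)$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item The class $z$ is the image of some $z_F\in H_3(Y_F;\Z/2)$. If $w\cap\partial z=0$ in $H_1(Y;\Z/2)$, we may choose $z_F$ with $w\cap z_F=0$.
\item Any such $z_F$ is the image of a class $z_L\in H_3(L;\Z/2)$ under a map $L\to Y_F$ over $BF$, where
\[
L=\big(BF\vee S^2\vee\dots\vee S^2\big)\cup e^3,
\]
the abelian group $\pi_2L$ is torsion-free, and $H_3(\wt L)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\overline C$ be the reduced mod $2$ chain complex of $\wt Y$. The map $H_4(BF,Y_F;\Z/2)\to H_4(B\pi,Y;\Z/2)$ is the map of hyperhomology groups $\HH_3(F;\overline C)\to\HH_3(\pi;\overline C)$. The pair $(B\pi,BF)$ is 1-connected, and $\overline C$ has no homology below degree $2$. So the relative hyperhomology vanishes in degree $3$, and the map is onto.

Suppose that $w\cap\partial z=0$ but $w\cap z_F\neq0$. Then $w\cap z_F\in H_1(F;\Z/2)$ is represented by an element $r\in\ker(F\to\pi)$. Moreover $w(a)=1$ for some $a\in\pi_2Y$, since otherwise $w$ would vanish on $Y_F$. A null-homotopy $D^2\to B\pi$ of $r$ is covered by a map $D^2\times S^2\to Y$ which represents $a$ on each fibre. Its restriction to the boundary lifts to $S^1\times S^2\to Y_F$. The resulting class $z'\in H_3(Y_F;\Z/2)$ has $w\cap z'=[r]$. It maps to zero in $H_4(B\pi,Y;\Z/2)$, because $H_4(D^2,D^2\times S^2;\Z/2)=0$. Replace $z_F$ by $z_F+z'$.

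(ii) The fibration $Y_F\to BF$ has a section, so $Y_F$ has a CW model with 2-skeleton $BF\vee\bigvee S^2$. Represent $z_F$ by a finite sum of 3-cells. Let $u$ be the sum of their attaching maps, which lies in $\pi_2$ of a finite subwedge containing $BF$. Add one more 2-sphere $b$ to this subwedge and map it to the basepoint. Let $L$ be obtained by attaching a 3-cell along $u+(t-1)b$, where $t$ is a free generator of $F$. Map this cell to $Y_F$ by the sum of the characteristic maps. It is a mod $2$ cycle, and its image is $z_F$.

The element $t-1$ is not a zero divisor in $\Z F$, or in $\mathbb F_pF$ for any prime $p$. So the boundary map $C_3(\wt L)\to C_2(\wt L)$ is injective, both integrally and modulo every prime. Hence $H_3(\wt L)=0$ and $H_2(\wt L)$ is torsion-free.
\end{proof}

\section{The hypersurface $Q$ and its filling}\label{hypersurface}

Keep $f$ and $z$ as in \eqref{z}, and write $w_2=w_2(M)$. Choose $z_F$, $z_L$ and $L\to M$ by Lemma~\ref{complexL}. For now $z_F$ is any lift of $z$.

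\subsection{Moving the structure to $Q$}

\begin{lemma}\label{embed}
There is a compact 6-manifold $N$ in the interior of $M\times I$, with handles of index at most $3$, and a homotopy equivalence $L\simeq N$ over $M$.
\end{lemma}

\begin{proof}
Remove from the interior of $M$ a locally flat, properly embedded 1-manifold dual to $\ks(M)$. What remains is smoothable, and its inclusion in $M$ is 3-connected. So we may work in its product with $(0,1)$, a smooth 6-manifold.

By general position the 2-skeleton of $L$ embeds. Let $N_2$ be a handlebody neighbourhood of it, with exterior $E_2$. Since $3+2<6$, the 3-cell of $L$ is represented by a map $(D^3,S^2)\to(E_2,\partial N_2)$. We may take this to be an immersion with embedded boundary and isolated double points. The map $\pi_1\partial N_2=F\to\pi_1E_2=\pi$ is onto, so the double points can be piped off across the boundary \cite[Chapter 4]{Wall}. Let $N$ be the union of $N_2$ and a neighbourhood of the resulting embedded disc.
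\end{proof}

Put $Q=\partial N$ and $E=(M\times I)\setminus\operatorname{int}N$. Turning the handles of $N$ upside down shows that $(N,Q)$ and $(M\times I,E)$ are 2-connected. In particular $\pi_1Q=F$ and $\pi_1E=\pi$. Let $\hat f$ be the structure on $\partial(M\times I)$ which is $f$ on $M\times1$ and the identity elsewhere.

\begin{lemma}\label{move}
There are a structure $\phi\colon Q'\to Q$ and a simple homotopy equivalence of compact manifolds $\Theta\colon E'\to E$ which restricts to $\hat f\sqcup\phi$ on the boundary. Moreover
\[
\ks(Q')\cap[Q']=w_2\cap z_F\in H_1(F;\Z/2)\qquad\text{and}\qquad\kappa(f)=w_2\cap\partial z\in H_1(\pi;\Z/2).
\]
\end{lemma}

\begin{proof}
Regard $z_L$ as an element of $H_4(BF,N;\Z/2)$, and let $v=\iota(z_L)\in\cS_6(N)$. Then $2v=0$, and by naturality $v$ maps to $s(f)\in\cS_6(M\times I)$. Let $e\in\cS_6(E)$ be the image of $s(\hat f)$. It also maps to $s(f)$. By \ref{S1} there is a commutative diagram with exact rows
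\[
\begin{CD}
H_6(N,Q;\LL)@>>>\cS_6(Q)@>>>\cS_6(N)@>>>H_5(N,Q;\LL)\\
@VV{\cong}V@VVV@VVV@VV{\cong}V\\
H_6(M\times I,E;\LL)@>>>\cS_6(E)@>>>\cS_6(M\times I)@>>>H_5(M\times I,E;\LL)
\end{CD}
\]
whose outer vertical maps are excision isomorphisms. The elements $v$ and $-e$ have the same image in $\cS_6(M\times I)$. A diagram chase gives $q\in\cS_6(Q)$ mapping to both of them. Orient $Q$ as part of $\partial E$, and use \ref{S2} to write $q=s(\phi)$. Then $\hat f\sqcup\phi$ maps to zero in $\cS_6(E)$, and \ref{S3} provides $\Theta$.

Let $k\in H^2(Q;\Z/2)$ be the Kervaire class of $\phi$. By \ref{S1} and \ref{S2}, the class $k\cap[Q]$ maps to $z_L\in H_3(N;\Z/2)$. On slices, $\phi$ restricts to degree one normal maps $V_i'\to V_i$. Each $V_i$ bounds in $N$, so $\sigma(V_i)=0$ and $\ks(V_i)=0$. Novikov's theorem gives $\sigma(V_i')=0$. By \eqref{ksformula} and Wu's formula,
\[
\ks(V_i')=\langle k^2,[V_i]\rangle=\langle w_2k,[V_i]\rangle .
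\]
Therefore $\ks(Q')\cap[Q']=w_2\cap(k\cap[Q])=w_2\cap z_F$ in $H_1(F;\Z/2)$. Finally, $E'$ is a bordism over $B\pi$ from $Q'$ to $M'\cup_\partial M$. So the image of this class in $H_1(\pi;\Z/2)$ is $\kappa(f)$.
\end{proof}

\subsection{Filling in $Q'$}

Put $R=\Z F$.

\begin{lemma}\label{fill}
Suppose that $\ks(Q')=0$. Then $Q'$ bounds a compact, connected manifold $N'$ such that $\pi_1Q'\to\pi_1N'$ is an isomorphism, and there is a chain equivalence $\psi$ of $R$-complexes making the square
\[
\begin{CD}
C(\wt{Q'})@>>>C(\wt{N'})\\
@V{\phi_*}VV@VV{\psi}V\\
C(\wt Q)@>>>C(\wt N)
\end{CD}
\]
commute up to chain homotopy.
\end{lemma}

\begin{proof}
Let $P$ be the second Postnikov section of $N$, and let $w$ be the pair of classes on $P$ which restricts to $(w_1(N),w_2(N))$. Stiefel--Whitney classes are homotopy invariants, so $Q'\to Q\to N\to P$ represents a class in $\Omega_5(P,w)$. Its fundamental class is zero, since $Q$ bounds $N$. Its slices have $\sigma=0$ and $\ks=0$, and $\pi_2P=\pi_2L$ is torsion-free. By Lemma~\ref{test} it has a null-bordism $N'\to P$.

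After surgery below the middle dimension \cite[\S3]{Kreck99}, we may assume that $N'\to P$ is an isomorphism on $\pi_1$ and $\pi_2$. Then $(N',Q')$ is 2-connected. By duality, $H^i(N';-)=0$ and $H_i(\wt{N'})=0$ for $i\ge4$.

Let $D$ be the truncation of $C(\wt P)$ which retains only its homology in degrees at most $2$. Since $H_i(\wt N)=0$ for $i\ge3$, the map $C(\wt N)\to D$ is a quasi-isomorphism. So $C(\wt{N'})\to D$ lifts, uniquely up to homotopy, to a map $\psi\colon C(\wt{N'})\to C(\wt N)$. Uniqueness of lifts shows that the square commutes. The only homology of the fibre of $\psi$ is $K=H_3(\wt{N'})$, in degree $3$. It remains to kill $K$.

Since $H^4(N;K)=0$, the map $\psi$ splits, and $C(\wt{N'})\simeq C(\wt N)\oplus K[3]$ in the derived category. Hence $K$ is finitely generated. It is projective because $H^4(N';-)=0$, and so it is free. Evaluation gives a surjection
\[
H^3(N';R)\to K^*=\operatorname{Hom}_R(K,R)
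\]
which vanishes on the image of $\psi^*$.

We claim that the intersection form $\lambda$ on $K$ is non-singular. Under duality, the image of $H^3(N';R)\to H^3(Q';R)$ corresponds to the kernel of $H_2(\wt{Q'})\to\pi_2P$. The same holds for $N$ and $Q$. As $\phi$ has degree one, $\phi^*$ identifies the two images. Thus each $x\in H^3(N';R)$ can be altered by an element of the image of $\psi^*$ so that it restricts to zero on $Q'$. It is then dual to an element of $K$. So the adjoint $K\to K^*$ of $\lambda$ is onto. Its dual is then injective, and equals the adjoint up to sign. This proves the claim.

The group $F$ has no element of order two, so the skew-hermitian form $\lambda$ admits a quadratic refinement. The group $L_6(R)$ is generated by the Arf form, whose underlying skew-hermitian form is hyperbolic. After taking connected sums of $N'$ with copies of $S^3\times S^3$, we may therefore assume that $\lambda$ is hyperbolic.

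The interior of $N'$ is smoothable, as $H^i(N';-)=0$ for $i\geq4$, and $\pi_3N'\to K$ is onto by the Hurewicz theorem. Represent a hyperbolic basis of $K$ by immersed 3-spheres. Their normal bundles are trivial, since $\pi_2SO(3)=0$. The self-intersection invariant $\mu\in R/\{x+\bar x\}$ of each sphere satisfies $\mu=\bar\mu$ in $R$. Hence $\mu$ is a multiple of $1$, and can be removed by adding a local double point. The Whitney trick now gives embedded spheres which meet only in the prescribed points. Thus
\[
N'\cong N''\#(S^3\times S^3)\#\cdots\#(S^3\times S^3),\qquad H_3(\wt{N''})=0.
\]
The map to $P$ extends over $N''$ because $\pi_5P=0$, and it is still an isomorphism on $\pi_1$ and $\pi_2$. Replace $N'$ by $N''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{move}, $\kappa(f)=w_2\cap\partial z$, and this is the image of $w_2\cap z_F$. If $\wt M$ is spin, then $w_2$ vanishes on $M_F$, so $\kappa(f)=0$. This proves the last statement.

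Now assume that $\kappa(f)=0$. By Lemma~\ref{complexL}(i) we may repeat the construction with a class $z_F$ for which $w_2\cap z_F=0$. Then $\ks(Q')=0$ by Lemma~\ref{move}, and Lemma~\ref{fill} gives $N'$. Put
\[
W=E'\cup_{Q'}N'.
\]
This is a cobordism from $M$ to $M'$ which is a product along $\partial M$. Van Kampen's theorem gives $\pi_1W=\pi$.

The $\Z\pi$-complex $C(\wt W)$ is the homotopy pushout of
\[
C(\wt{E'})\longleftarrow\Z\pi\otimes_RC(\wt{Q'})\longrightarrow\Z\pi\otimes_RC(\wt{N'}),
\]
and $C(\wt M\times I)$ is obtained in the same way from $E$, $Q$ and $N$. Hence $\Theta_*$, $\phi_*$ and $\psi$ combine to give a chain equivalence $\Psi\colon C(\wt W)\to C(\wt M\times I)$ extending $\Theta_*$. It is simple by the sum formula, since $\Theta$ is simple and $\Wh(F)=0$.

On the two ends of $W$, the map $\Psi$ restricts to the identity and to $f_*$. Both are simple equivalences, so $W$ is an $s$-cobordism. The $s$-cobordism theorem in dimension six \cite{KS} gives a homeomorphism $M'\to M$ which agrees with $f$ on the boundary. It is homotopic to the composite $M'\to W\simeq M$. It therefore agrees with $f$ on $\pi_1$, and is chain homotopic to $f$ on universal covers.
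\end{proof}

\section{Analysis of the invariants}\label{analysis}

We first consider finite groups. If $\pi$ is finite and $M$ is oriented, put $\rho(f)=\rho(M'\cup_\partial-M)$. For closed $M$ this is $\rho(M')-\rho(M)$.

\begin{prop}\label{finite}
Let $\pi$ be finite and $M$ oriented. If $\rho(f)=0$, then $s_\pi(f)$ has finite order. If $\pi$ has odd order, then $\cS_6(B\pi)$ is torsion-free.
\end{prop}

\begin{proof}
Crowley and Macko \cite[Theorem 1.1]{CM} show that $\rho$ is a homomorphism from $\cS_6(M)$ to a rational vector space. (If $\partial M\neq\emptyset$, apply their theorem to the double of $M$.) On the image of $L_6^s(\Z\pi)$ it is the multisignature, whose kernel is finite \cite{WallVI}. Since $H_5(M;\LL)$ is finite, the first statement follows from \eqref{ses}.

Let $\pi$ have odd order. Then $L_6^s(\Z\pi)$ is the sum of $L_6(\Z)$ and a free abelian group \cite{Bak,WallVI}. Also $H_6(B\pi;\LL)$ is finite and $H_5(B\pi;\LL)=H_1(\pi;\Z)$. By \eqref{ses}, a non-zero torsion element of $\cS_6(B\pi)$ has non-zero image in $H_1(\pi;\Z)$. It therefore stays non-zero in $\cS_6(B\Z/n)$ for some cyclic quotient $\Z/n$ of $\pi$. By \ref{S1}, the last group is the structure group of a 5-dimensional lens space. But $\rho$ is injective on that group \cite[Theorem 14E.7]{Wall}, so it is torsion-free.
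\end{proof}

\begin{prop}\label{FJ}
If $\pi$ satisfies \textup{(FJ)}, then $\Wh(\pi)=0$ and $\cS_6(B\pi)=0$.
\end{prop}

\begin{proof}
For torsion-free $\pi$, the Farrell--Jones conjecture gives $\Wh(\pi)=0$ and an assembly isomorphism $H_*(B\pi;\mathbf L)\cong L^s_*(\Z\pi)$, where $\mathbf L$ is the periodic $L$-spectrum \cite{Lueck}. Hence $\cS_6(B\pi)\cong H_6(B\pi;\mathbf L/\LL)$. The spectrum $\mathbf L/\LL$ has homotopy only in non-positive degrees, and $\pi$ has no homology above degree $5$.
\end{proof}

We turn to smooth structures. Those on $M$ which agree with a given one near the boundary are classified up to isotopy by $H^3(M,\partial M;\Z/2)\cong H_2(M;\Z/2)$ \cite[Essay IV]{KS}.

\begin{prop}\label{smooth}
Two such smooth structures whose difference maps to zero in $H_2(\pi;\Z/2)$ are diffeomorphic relative to the boundary.
\end{prop}

\begin{proof}
By Hopf's exact sequence, the difference is represented by a 2-sphere. Embed it smoothly with respect to the first structure, with normal disc bundle $U$. After an isotopy the two structures agree outside the interior of $U$. Let $U'$ denote $U$ with the second structure.

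The smooth manifold $U'\cup_\partial-U$ is homeomorphic to $U\cup_\partial-U$. By \cite[Theorem 2.2]{Barden} there is an orientation-preserving diffeomorphism between them which is the identity on $H_2$. Homotopic embeddings of $S^2$ in a simply connected 5-manifold are isotopic \cite{Haefliger}. So we may assume that the diffeomorphism fixes the core of $-U$ and is a bundle automorphism on $-U$. This automorphism is isotopic to the identity, since $\pi_2SO(3)=0$ and the base is simply connected. We obtain a diffeomorphism $U'\cong U$ relative to the boundary, and extend it by the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
(1) The group $\cS_6(B\pi)$ is finitely generated. By Proposition~\ref{finite}, the pair $(s_\pi(f),\kappa(f))$ lies in a finite set depending only on $\pi$. It is zero if $\pi$ has odd order. If two structures $f_1,f_2$ have the same pair, then the composition formula \cite{Comp}
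\[
s(f_2)=s(f_1)+(f_1)_*s(f_1^{-1}f_2)
\]
shows that Theorem~\ref{main} applies to $f_1^{-1}f_2$.

(2) Combine Theorem~\ref{main} and Proposition~\ref{FJ}.

(3) See Proposition~\ref{smooth}.
\end{proof}

Kreck and L\"uck \cite{KL} call a closed oriented manifold \emph{Borel} if every oriented homotopy equivalence to it agrees on $\pi_1$ with an oriented homeomorphism, and they ask which manifolds are Borel. Lemma~\ref{move} computes all values of $\kappa$ when $\cS_6(B\pi)=0$. So a closed oriented 5-manifold whose group satisfies (FJ) is Borel if and only if
\[
w_2(M)\cap\ker\big(H_3(M;\Z/2)\to H_3(\pi;\Z/2)\big)=0 .
\]
The following example shows that the bound on the dimension of $\pi$ is sharp. It uses the idea behind Weinberger's higher $\rho$-invariants \cite{Wein}.

\begin{eg}\label{sharp}
Let $N$ be a regular neighbourhood of the 2-skeleton $K$ of $T^6$. Let $M=\partial N$, so that $\pi=\Z^6$. Rationally, $L_6(\Z\pi)\cong H_6(\pi)\oplus H_2(\pi)$ \cite[Theorem 13A.8]{Wall}. The first coordinate of the symmetric signature of a closed 6-manifold over $T^6$ is its degree. Choose $\theta\in L_6(\Z\pi)$ with first coordinate $m\ne0$. Realise $k\theta$ by a smooth cobordism $W_k$ from $M$ to a manifold $M_k\simeq M$, with only 3-handles, and put $N_k=N\cup W_k$.

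Suppose that $M_k$ and $M_l$ are homeomorphic. Gluing gives a closed manifold $Z=N_k\cup N_l$ and a degree one normal map from $Z$ to a Poincar\'e complex $N\cup N$. The latter has no 3-cells, so its symmetric signature is zero. Hence $Z\to T^6$ has degree $(k\pm l)m$.

On the other hand, the 3-handles of $W_k$ and $W_l$ are attached along null-homotopic spheres, from either side. So $Z$ has a cell structure with 3-skeleton $K\vee\bigvee S^3$. Then $Z\to T^6$ is zero on $H^3$, and so has degree zero. Thus $k=\pm l$, and the smooth manifolds $M_0,M_1,M_2,\dots$ are homotopy equivalent but pairwise non-homeomorphic. \qed
\end{eg}

\section{Applications}\label{applications}

\subsection{Pseudo-isotopy of 4-manifolds}

\begin{proof}[Proof of Theorem~\ref{pseudo}]
A homotopy $g_t$ from the identity to $g$ defines a structure $f(x,t)=(g_t(x),t)$ on $M=X\times I$. It is simple because it is freely homotopic to the identity. A homeomorphism of $M$ which agrees with $f$ on the boundary is exactly a pseudo-isotopy from the identity to $g$.

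(1) We have $s_\pi(f)=0$ by Proposition~\ref{FJ}. If $g$ is a diffeomorphism, then $M'\cup_\partial M$ is smooth, and so $\kappa(f)=0$. Theorem~\ref{main} applies in this case, and also when $\wt X$ is spin.

(2) Here $M'\cup_\partial-M$ is the mapping torus of $g$, and $H_1(\pi;\Z/2)=0$. If its $\rho$-invariant vanishes, apply Proposition~\ref{finite} and Theorem~\ref{main}. Conversely, a pseudo-isotopy gives a homotopy for which the mapping torus is homeomorphic over $B\pi$ to $X\times S^1$, which has $\rho=0$.

For the last statement, pull back the smooth structure of $X\times I$ along the pseudo-isotopy and apply Proposition~\ref{smooth}.
\end{proof}

\subsection{Homotopy types and algebraic data}

From now on manifolds are closed and oriented, and neither $\pi$ nor $H_1(\pi;\Z)$ has an element of order two. Put $\Lambda=\Z\pi$. We reduce Theorem~\ref{homotopy} to a bordism problem using the following lemma, a simple instance of Kreck's modified surgery \cite{Kreck99}.

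\begin{lemma}\label{bordant}
Let $P$ be a 2-type, and let $M_0\to P$ and $M_1\to P$ be 3-connected maps from 5-manifolds which represent the same class in $\Omega_5(P,w)$. Then $M_0$ and $M_1$ are oriented homotopy equivalent.
\end{lemma}

\begin{proof}
Choose a bordism $W$ with $W\to P$ 3-connected. Then $(W,M_1)$ is 2-connected, so $H^i(W,M_0;-)=0$ for $i\geq4$. As $(P,M_0)$ is 3-connected, $W\to P$ compresses to a retraction $W\to M_0$. Its restriction to $M_1$ has degree one and is an isomorphism on $\pi_1$ and $\pi_2$. The kernel modules of this map vanish in degrees at most $2$, and hence in all degrees by duality.
\end{proof}

\subsubsection{Fundamental classes}

Fix a 5-manifold with fundamental group $\pi$ and symmetric complex $(C,\varphi)$. Here $\varphi$ lies in
\[
Q^5(C)=H_5\big((C\otimes_\Lambda C)^{hC_2}\big).
\]
Let $X$ be the universal cover of a finite simplicial model of this manifold, and let $G=\Z X$ be the free simplicial abelian group on $X$. Let $\overline G$ and $G_1$ be the subsets of augmentation $0$ and $1$. The group $\pi$ acts freely on $G_1$, and we put $Z=G_1/\pi$. Linear extension $\Z[G_1]\to G$ gives a chain map $r\colon C(\wt Z)\to C$.

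Let $M$ be any 5-manifold with an equivalence $h$ from its symmetric complex to $(C,\varphi)$. Replacing $h$ by $-h$ if necessary, we may assume that $h$ preserves augmentations. By the Dold--Kan correspondence, $h$ induces a map $j\colon M\to Z$ with $rj_*=h$. By the Hurewicz theorem, $j$ is 3-connected.

\begin{lemma}\label{fundamental}
As $(M,h)$ varies, the class $j_*[M]\in H_5(Z)$ takes at most $|H_7(\pi;\Z/2)|$ values.
\end{lemma}

\begin{proof}
Let $\Gamma G=(G\otimes G)^{C_2}$. Define $\Z[G_1]\to\Gamma G$ by $[x]\mapsto x\otimes x$, and let $J$ be its image. Consider the composite
\[
\Phi\colon H_5(Z)=\HH_5\big(\pi;\Z[G_1]\big)\xrightarrow{a}\HH_5(\pi;J)\xrightarrow{b}\HH_5(\pi;\Gamma G)\xrightarrow{e}Q^5(C).
\]
Here $e$ passes to coinvariants, and then from fixed points to homotopy fixed points. Thus $\Phi$ is the symmetric construction on $Z$ followed by $r$, and $\Phi(j_*[M])=\varphi$. It suffices to bound the kernel of $\Phi$.

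A vertex of $X$ identifies $G_1$ with $\overline G$, and $\Gamma G$ with $\Z\oplus\overline G\oplus\Gamma\overline G$. Our map becomes $[x]\mapsto(1,x,x\otimes x)$. Let $I$ be the augmentation ideal of the group ring $\Z[\overline G]$. The map kills $I^3$ and is the identity on $I/I^2=\overline G$. On $I^2/I^3=\Sym^2\overline G$ it is the symmetrisation $\Sym^2\overline G\to\Gamma\overline G$, which is injective with cokernel $\overline G/2$. So its kernel is $I^3$, and the inclusion of $\Gamma\overline G$ induces a $\pi$-equivariant isomorphism $\overline G/2\cong\Gamma G/J$.

Since $\overline G$ is 1-connected, $I^k/I^{k+1}=\Sym^k\overline G$ is $(2k-1)$-connected \cite[\S12]{DP}. The ideal $I$ is connected and levelwise regular, so $I^k$ is $(k-1)$-connected by Quillen's convergence theorem \cite[Theorem 6.12]{Quillen}. Hence $I^3$ is 5-connected, and $a$ is injective.

The kernel of $b$ is a quotient of $\HH_6(\pi;\overline G/2)$. This group is $H_7(\pi;\Z/2)$, since $X/\pi$ has no homology above degree $5$.

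As $\pi$ has no involutions, it acts freely on unordered pairs of simplices of $X$. So $\HH_*(\pi;\Gamma G)$ is the homology of $C(S)^{C_2}$, where $S=(X\times X)/\pi$. This simplicial set is finite-dimensional, and its fixed set is $X/\pi$. Hence the cofibre of $C(S)^{C_2}\to C(S)^{hC_2}$ is the same as for the fixed set. Its sixth homology group is $\prod_{i\ge1}H_{6+2i}(X/\pi;\Z/2)=0$, so $e$ is injective.
\end{proof}

\subsubsection{Elementary bordism classes}

Let $P$ be the second Postnikov section of $Z$. Put $A=\pi_2P$, and let $w\in H^2(P;\Z/2)$. The group $H_4(\wt P)$ is Whitehead's group $\Gamma(A)$. It is generated by the fundamental classes $\gamma(a)$ of the maps $\CP^2\to\wt P$ corresponding to elements $a\in A$.

Write $\mathcal F_p$ for the filtration of $\Omega_5(P,w)$ given by \eqref{james}. Thus $\mathcal F_4$ consists of the classes with zero fundamental class. Let $\cD\subseteq\mathcal F_4$ be the subgroup of classes whose leading term in $E^\infty_{4,1}$ comes from $\Gamma(A)$.

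Call a class in $\Omega_5(P,w)$ \emph{elementary} if it is the image of a class in $\Omega_5(Y,w)$ with zero fundamental class, for some connected $Y\to P$ with $\pi_1Y$ finitely generated free and $\pi_2Y$ torsion-free. Such spaces $Y$ are closed under wedge sums, so the elementary classes form a subgroup $\cN$.

\begin{lemma}\label{index}
The index of $\cD\cap\cN$ in $\cD$ is at most $|H_3(\pi;\Z/2)|$.
\end{lemma}

\begin{proof}
For any $Y$, the elements of $E^2_{3,2}$ and the $d_2$-cycles in $E^2_{4,1}$ are permanent cycles, since $E_{1,3}=0$ and $E_{0,4}$ survives. Let $c_*\colon H_3(P;\Z/2)\to H_3(\pi;\Z/2)$ be the natural map.

We have $\mathcal F_2=\mathcal F_1\subseteq\cN$, since these classes are carried by circles. The group $\mathcal F_3/\mathcal F_2$ is a quotient of $H_3(P;\Z/2)$. By Lemma~\ref{complexL}, each element of $\ker c_*$ comes from $H_3(L;\Z/2)$ for some $L$ with free $\pi_1$ and torsion-free $\pi_2$. It is therefore the leading term of an elementary class. So $\mathcal F_3\cap\cN$ has index at most $|\operatorname{im}c_*|$ in $\mathcal F_3$.

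The differential $d_2\colon E_{4,1}\to E_{2,2}$ for $\wt P$ induces a homomorphism
\[
\delta\colon\Gamma(A)\to A\otimes_\Lambda\Z/2,\qquad\delta\gamma(a)=(1+w(a))a,
\]
where the formula is checked on $\CP^2$. Let $U\subseteq\Gamma(A)$ be the subgroup of elements which give $d_2$-cycles for $P$. It surjects onto $\cD/\mathcal F_3$. The map $\delta$ sends $U$ into the kernel of $A\otimes_\Lambda\Z/2\to H_2(P;\Z/2)$, which is $\operatorname{coker}c_*$. It now suffices to show that each $u\in\ker\delta$ gives the leading term of an elementary class.

Let $Y$ be the second Postnikov section of a wedge $BF\vee\bigvee S^2$, with a map $Y\to P$ which is onto on $\pi_1$ and $\pi_2$. Then $A_0=\pi_2Y$ is a free $\Z F$-module. Lift $u$ to $u_0\in\Gamma(A_0)$. By right exactness, $\delta u_0\in A_0\otimes_{\Z F}\Z/2$ is the class of some $k\in\ker(A_0\to A)$. We have $w(k)=0$, so $\delta\gamma(k)=k$. Hence $u_0+\gamma(k)$ is a lift of $u$ which is a $d_2$-cycle for $Y$. It is the leading term of a class in $\Omega_5(Y,w)$ with zero fundamental class, as required.
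\end{proof}

A class in $\Omega_5(P,w)$ has a Kirby--Siebenmann class in $H_1(\pi;\Z/2)$ and an $L$-class in $H_1(\pi;\mathbb Q)$. The second records its codimension one signatures. For $y\in H_1(\pi;\Z)$, let $S^1_y\to P$ be a circle representing $y$.

\begin{lemma}\label{elementary}
If both of these invariants vanish on $d\in\cN$, then $d=[S^1_y\times E_8]$ for some $y$ of odd order.
\end{lemma}

\begin{proof}
Let $d$ be the image of $d_0\in\Omega_5(Y,w)$. We may assume that $F=\pi_1Y\to\pi$ is onto. Apply Lemma~\ref{test} to the second Postnikov section of $Y$, and put
\[
y_0=\sum\tfrac18\sigma(V_i)[t_i]\in H_1(F;\Z).
\]
Its image $y\in H_1(\pi;\Z)$ is torsion, and so has odd order. The class $d_1=d_0-[S^1_{y_0}\times E_8]$ has slices of signature zero, and $\ks(d_1)\in H_1(F;\Z/2)$ maps to zero in $H_1(\pi;\Z/2)$. If $\ks(d_1)=0$, we are done by Lemma~\ref{test}.

Otherwise $w$ is non-zero on $\pi_2Y$, and $\ks(d_1)=[x]$ for some $1\neq x\in\ker(F\to\pi)$. Form $Y'$ by gluing $S^1\times\CP^2$ to $Y$, identifying $S^1$ with the loop $x$. Then $\pi_1Y'=F$ and $\pi_2Y'=\pi_2Y\oplus\Z[F/\langle x\rangle]$. Since $x$ is null-homotopic in $P$, the map $Y\to P$ extends over $D^2\times\CP^2$, and we may arrange that $w$ is non-zero on $\CP^2$.

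The class $S^1\times(*\CP^2\sqcup-\CP^2)$ over $Y'$ bounds over $P$. It has zero fundamental class, slices of signature zero, and $\ks=[x]$. Add it to $d_1$ and apply Lemma~\ref{test} to the second Postnikov section of $Y'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homotopy}]
By Lemma~\ref{fundamental}, it suffices to show that the manifolds with a given value of $j_*[M]$ fall into at most $|H_3(\pi;\Z/2)|$ homotopy types. Fix one of them, $M_0$, and let $w\in H^2(Z;\Z/2)=H^2(P;\Z/2)$ restrict to $w_2(M_0)$. Let $M$ be another. For $x\in H^3(Z;\Z/2)$, the class $Sq^2x+wx$ vanishes on the common fundamental class. As $j^*$ is onto, Wu's formula gives $j^*w=w_2(M)$.

So $[M]-[M_0]$ is a class in $\Omega_5(Z,w)$ with zero fundamental class. Its leading term is represented by some $u\in H_4(Z;\Z/2)$. The map $j$ is 3-connected and split injective on chains. Hence $H_4(\wt Z)\to H_4(\wt Z,\wt M)\to H_4(Z,M;\Z/2)$ is onto. Thus $u$ is the sum of an element from $H_4(\wt Z)$ and an element $j_*(x\cap[M])$, with $x\in H^1(M;\Z/2)$.

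The class $x$ has an integral lift, dual to a two-sided hypersurface $V$. Changing the normal structure of $M$ by $x$ adds to $[M]$ the product of $V$ with the non-bounding spin circle. This product has leading term $j_*(x\cap[M])$. After this change, the image of $[M]-[M_0]$ in $\Omega_5(P,w)$ lies in $\cD$.

By Lemma~\ref{index}, it remains to show that two of our manifolds $M,M'$ with $[M']-[M]\in\cN$ are homotopy equivalent. They have the same Kirby--Siebenmann class. They also have the same symmetric signature in $L^5(\Lambda)$, and this determines the codimension one signatures. By Lemma~\ref{elementary}, $[M']=[M]+[S^1_y\times E_8]$ with $y$ of odd order.

Replace a tubular neighbourhood $S^1\times D^4$ of $y$ in $M$ by the product of $S^1$ with the punctured $E_8$. This gives a degree one normal map $M''\to M$ with $[M'']=[M']$. Its surgery obstruction in $L_5^h(\Lambda)$ is the assembly of $y\in H_1(\pi;L_4(\Z))$, so it has odd order. Its symmetrisation is the difference of the symmetric signatures of $M'$ and $M$, which is zero. The kernel of symmetrisation is killed by $8$ \cite[I, \S8]{ATS}, so the obstruction vanishes. We may therefore assume that $M''\to M$ is a homotopy equivalence. Lemma~\ref{bordant} now gives $M'\simeq M''\simeq M$.
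\end{proof}

\begin{thebibliography}{99}

\bibitem{ACS} S. Amelotte, T. Cutler, T. So, {\it Suspension splittings of 5-dimensional Poincar\'e duality complexes and their applications}, preprint (2023).

\bibitem{Bak} A. Bak, {\it The computation of even dimension surgery groups of odd torsion groups}, Comm. Algebra \textbf{6} (1978).

\bibitem{Barden} D. Barden, {\it Simply connected five-manifolds}, Ann. of Math. \textbf{82} (1965), 365--385.

\bibitem{Bass} H. Bass, {\it Projective modules over free groups are free}, J. Algebra \textbf{1} (1964), 367--373.

\bibitem{Cappell} S. Cappell, {\it Mayer--Vietoris sequences in hermitian K-theory}, in Algebraic K-theory III, Lecture Notes in Math. \textbf{343}, Springer (1973).

\bibitem{CH} T. Cochran, N. Habegger, {\it On the homotopy theory of simply connected four manifolds}, Topology \textbf{29} (1990), 419--440.

\bibitem{CM} D. Crowley, T. Macko, {\it The additivity of the $\rho$-invariant and periodicity in topological surgery}, Algebr. Geom. Topol. \textbf{11} (2011), 1915--1959.

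\bibitem{DP} A. Dold, D. Puppe, {\it Homologie nicht-additiver Funktoren. Anwendungen}, Ann. Inst. Fourier \textbf{11} (1961), 201--312.

\bibitem{Haefliger} A. Haefliger, {\it Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es}, Comment. Math. Helv. \textbf{36} (1961), 47--82.

\bibitem{HS} I. Hambleton, Y. Su, {\it On certain 5-manifolds with fundamental group of order 2}, Quart. J. Math. \textbf{64} (2013), 149--175.

\bibitem{KS} R. Kirby, L. Siebenmann, {\it Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies \textbf{88}, Princeton (1977).

\bibitem{KT} R. Kirby, L. Taylor, {\it A survey of 4-manifolds through the eyes of surgery}, in Surveys on surgery theory, Vol. 2, Princeton (2001).

\bibitem{KK} M. Krannich, A. Kupers, {\it A note on homotopy and pseudoisotopy of diffeomorphisms of 4-manifolds}, arXiv:2402.16167.

\bibitem{Kreck79} M. Kreck, {\it Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, in Lecture Notes in Math. \textbf{763}, Springer (1979).

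\bibitem{Kreck99} M. Kreck, {\it Surgery and duality}, Ann. of Math. \textbf{149} (1999), 707--754.

\bibitem{KL} M. Kreck, W. L\"uck, {\it Topological rigidity for non-aspherical manifolds}, Pure Appl. Math. Q. \textbf{5} (2009), 873--914.

\bibitem{KSu} M. Kreck, Y. Su, {\it On 5-manifolds with free fundamental group and simple boundary links in $S^5$}, Geom. Topol. \textbf{21} (2017), 2989--3008.

\bibitem{LZ} P. Li, Z. Zhu, {\it The homotopy decomposition of the suspension of a non-simply-connected 5-manifold}, arXiv:2311.16642.

\bibitem{Lueck} W. L\"uck, {\it Isomorphism conjectures in K- and L-theory}, Springer (2025).

\bibitem{Novikov} S. Novikov, {\it Rational Pontrjagin classes. Homeomorphism and homotopy type of closed manifolds I}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{29} (1965).

\bibitem{OPRW} P. Orson, M. Powell, O. Randal-Williams, {\it Smoothing topological pseudo-isotopies of 4-manifolds}, arXiv:2507.16984.

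\bibitem{Ott} S. Ottenburger, {\it A classification of 5-dimensional manifolds, souls of codimension two and non-diffeomorphic pairs}, arXiv:1103.0099.

\bibitem{Quillen} D. Quillen, {\it On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. \textbf{17} (1970), 65--87.

\bibitem{Quinn} F. Quinn, {\it Isotopy of 4-manifolds}, J. Differential Geom. \textbf{24} (1986), 343--372.

\bibitem{ATS} A. Ranicki, {\it The algebraic theory of surgery I, II}, Proc. London Math. Soc. \textbf{40} (1980), 87--283.

\bibitem{Ranicki} A. Ranicki, {\it Algebraic L-theory and topological manifolds}, Cambridge Tracts in Math. \textbf{102} (1992).

\bibitem{Comp} A. Ranicki, {\it A composition formula for manifold structures}, Pure Appl. Math. Q. \textbf{5} (2009), 701--727.

\bibitem{Smale} S. Smale, {\it On the structure of 5-manifolds}, Ann. of Math. \textbf{75} (1962), 38--46.

\bibitem{Stallings} J. Stallings, {\it Whitehead torsion of free products}, Ann. of Math. \textbf{82} (1965), 354--363.

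\bibitem{Teichner} P. Teichner, {\it On the signature of four-manifolds with universal covering spin}, Math. Ann. \textbf{295} (1993), 745--759.

\bibitem{WallVI} C. T. C. Wall, {\it Classification of Hermitian forms VI. Group rings}, Ann. of Math. \textbf{103} (1976), 1--80.

\bibitem{Wall} C. T. C. Wall, {\it Surgery on compact manifolds}, second edition, Amer. Math. Soc. (1999).

\bibitem{Wein} S. Weinberger, {\it Higher $\rho$-invariants}, Contemp. Math. \textbf{231} (1999), 315--320.

\bibitem{WXY} S. Weinberger, Z. Xie, G. Yu, {\it Additivity of higher rho invariants and nonrigidity of topological manifolds}, arXiv:1608.03661.

\end{thebibliography}
\end{document}
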